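\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\osc}{\operatorname*{osc}}

\title[Smoothness of graphs with prescribed Levi curvature]
{The Sharp H\"older Threshold for Smoothness of Graphs with Prescribed Levi Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

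\begin{document}

\begin{abstract}
Let $n\ge2$, and consider a pseudoconvex real hypersurface in $\C^{n+1}$ whose total Levi curvature, in the viscosity sense, is a smooth positive function. We prove that if the hypersurface is of class $C^{1,\alpha}$ with $\alpha>1-2/n$, then it is smooth. The exponent is sharp, even for constant curvature. Smoothness was previously known for $C^{2,\alpha}$ solutions. We also show that a Lipschitz solution is smooth near every point at which it is twice differentiable, so that the singular set of a convex solution is a closed null set. The proof combines a two-scale maximum principle for averages of a plurisubharmonic distance function with a small-perturbation theorem near the Heisenberg quadric.
\end{abstract}

\maketitle

\section{Introduction}

Write points of $\C^{n+1}$ as $(z,w)$, with $z\in\C^n$ and $w=t+is$. For a real function $u$ on an open set $\Omega\subset\C^n\times\R$, let $\Sigma=\{s=u(z,t)\}$ be its graph. If $u$ is differentiable, the complex tangent space of $\Sigma$ consists of the vectors $(\xi,b\cdot\xi)$, where
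\[
b_j=b_j[u]:=-\frac{2u_{z_j}}{u_t+i}.
\]
If $u\in C^2$, the Levi form of $\Sigma$ is the Hermitian matrix
\[
\cL[u]_{j\bar k}:=D^2u(Z_j,\bar Z_k),\qquad Z_j:=\partial_{z_j}+\tfrac12b_j\partial_t,
\]
and the total Levi curvature is
\begin{equation}\label{eq:curvature}
\mathcal K[u]=2^n\,\frac{1+u_t^2}{(1+|Du|^2)^{(n+2)/2}}\,\det\cL[u].
\end{equation}
Prescribing $\mathcal K[u]$ therefore leads to the Levi Monge--Amp\`ere equation
\begin{equation}\label{eq:main}
\det\cL[u]=g(x,u,Du),\qquad \cL[u]\ge0,\qquad x=(z,t)\in\Omega .
\end{equation}
Throughout, $g$ is smooth and positive, and solutions are understood in the viscosity sense recalled in Section~\ref{sec:prelim}. The equation involves second derivatives in only $2n$ of the $2n+1$ directions, and these directions depend on $Du$. It is not elliptic at any solution, and it is not concave in $u$.

Levi curvatures were studied by Bedford and Gaveau \cite{BG} and by Montanari and Lanconelli \cite{ML}. Lipschitz viscosity solutions of the Dirichlet problem were constructed by Slodkowski and Tomassini \cite{ST} and by Da Lio and Montanari \cite{DM}. For $n=1$ the equation is quasilinear, and Citti, Lanconelli and Montanari proved that Lipschitz solutions are smooth \cite{CLM}. For $n\ge2$ there is a gap. Montanari and Lascialfari showed that strictly pseudoconvex $C^{2,\alpha}$ solutions are smooth \cite{MLa}. On the other hand, Guti\'errez, Lanconelli and Montanari found Lipschitz solutions that are not $C^1$ when $n=2$, and are not $C^{1,\alpha}$ for any $\alpha>1-2/n$ when $n\ge3$ \cite{GLM}. This leaves the question of how much regularity forces a solution to be smooth.

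We show that the exponent of the counterexamples is the true threshold.

\begin{theorem}[Sharp H\"older threshold]\label{thm:main}
Let $n\ge2$ and $1-2/n<\alpha<1$. Every viscosity solution $u\in C^{1,\alpha}_{\rm loc}(\Omega)$ of \eqref{eq:main} belongs to $C^\infty(\Omega)$.
\end{theorem}

Thus in $\C^3$ any H\"older modulus for the gradient suffices. In Section~\ref{sec:sharp} we give a nonsmooth solution of $\mathcal K[u]=1$ of class $C^{1,1-2/n}$, which for $n=2$ means Lipschitz.

The same threshold for the real Monge--Amp\`ere equation is due to Urbas \cite{Urbas} and Caffarelli \cite{Caf}. If $u$ does not depend on $t$, then \eqref{eq:main} is a complex Monge--Amp\`ere equation. For that equation, smoothness for $\alpha$ close to $1$ was proved by Li, Li and Zhang \cite{LLZ}, and the sharp range was obtained recently by Jin, Liu and Zhang \cite{JLZ}; see also \cite{JLZ,Lyu} for $k$-Hessian equations. We do not use these results. As far as we know, for \eqref{eq:main} the conclusion is new even for $C^{1,1}$ solutions.

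Part of the proof needs only a Lipschitz bound, and gives a pointwise criterion.

\begin{theorem}[Points of twice differentiability are regular]\label{thm:point}
Let $u$ be a locally Lipschitz viscosity solution of \eqref{eq:main}. If $u$ agrees with a quadratic polynomial up to $o(|x-p|^2)$ at a point $p$, then $u$ is smooth near $p$.
\end{theorem}

Alexandrov's theorem then has the following consequence.

\begin{corollary}[Partial regularity]\label{cor:partial}
A convex, or merely locally semiconvex, viscosity solution of \eqref{eq:main} is smooth outside a relatively closed set of Lebesgue measure zero.
\end{corollary}

We do not prove Corollary~\ref{cor:partial} for general Lipschitz solutions; see Section~\ref{sec:further}.

\subsection{Main mechanism}

For $p=(z_p,t_p)$ put $w_p=t_p+iu(p)$ and $b_p=b[u](p)$. The height of $\Sigma$ over its complex tangent plane at $p$ is measured by
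\begin{equation}\label{eq:phi}
\phi_p(\xi):=u\big(z_p+\xi,\ t_p+\re(b_p\cdot\xi)\big)-u(p)-\im(b_p\cdot\xi),
\qquad
\omega(p,r):=\sup_{|\xi|\le r}|\phi_p(\xi)| .
\end{equation}
The hypothesis of Theorem~\ref{thm:main} gives $\omega(p,r)\le Cr^{1+\alpha}$. The argument has three parts.

\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.2em]
\item Averages of $u$ need not be subsolutions. We average instead the plurisubharmonic function $-\log d$, where $d$ is the distance to $\Sigma$ along the $w$-lines. The average is taken along the complex hyperplane that makes it smallest. This costs only a small \emph{multiplicative} error in the complex Hessian, which matters because the Levi form may be very eccentric.

\item We touch $\Sigma$ by a level set of a convex combination of two such averages, at scales $\delta$ and $K\delta$. Strict concavity of $\log\det$ forces their Hessians to be comparable, and this improves the bound to $\omega(p,r)\le C_\gamma r^\gamma$ for every $\gamma<2$. The cost of localizing the contact point is negligible exactly when $\alpha>1-2/n$.

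\item After a holomorphic change of variables, $\Sigma$ is then close to a quadric. We prove a small-perturbation theorem in the spirit of Savin \cite{Savin}. His proof uses ellipticity in all directions. We replace it by an Aleksandrov--Bakelman--Pucci argument in the $z$ variables at one microscopic scale, followed by a barrier of Landis type \cite{Landis}; for such barriers in the Heisenberg group see \cite{GT}.
\end{enumerate}

\subsection{Organization}

Section~\ref{sec:prelim} contains the conventions and the quoted results, and Section~\ref{sec:distance} treats the distance function. Parts (i) and (ii) occupy Sections~\ref{sec:twoscale} and~\ref{sec:horizontal}. The small-perturbation theorem is proved in Section~\ref{sec:flat}, and the main theorems in Section~\ref{sec:proofs}. Sections~\ref{sec:sharp} and~\ref{sec:further} contain the example and some open questions.

\section{Preliminaries and external estimates}\label{sec:prelim}

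\subsection{Viscosity convention}

A continuous function $u$ is a \emph{subsolution} of \eqref{eq:main} if every $\varphi\in C^2$ touching $u$ from above at $x$ satisfies $\cL[\varphi]\ge0$ and $\det\cL[\varphi]\ge g(x,\varphi,D\varphi)$ at $x$. It is a \emph{supersolution} if every $\varphi\in C^2$ touching from below at $x$, with $\cL[\varphi](x)\ge0$, satisfies $\det\cL[\varphi]\le g(x,\varphi,D\varphi)$ at $x$. A solution is both.

All our results are local and concern Lipschitz solutions. We may therefore modify $g$ for large values of its arguments and assume that it is bounded.

For a real function $\varrho$ on $\C^{n+1}$ and a $(1,0)$-vector $V$, we write $\varrho_{V\bar V}$ for the complex Hessian of $\varrho$ evaluated on $V$. If $\partial_s\varrho<0$ at a point, the level set through that point is the graph of a function $\varphi$, and
\begin{equation}\label{eq:level}
\cL[\varphi](\xi,\bar\xi)=\frac{\varrho_{V\bar V}}{|\partial_s\varrho|},
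\qquad V=(\xi,b[\varphi]\cdot\xi).
\end{equation}
Where the complex Hessian of $\varrho$ is nonnegative, its Schur complement is the Hermitian form on $\C^n$ given by
\[
\cS[\varrho](\xi,\bar\xi):=\min\{\varrho_{V\bar V}:V=(\xi,\lambda),\ \lambda\in\C\}.
\]
The minimum is attained by a linear function $\lambda=\lambda(\xi)$.

\subsection{Holomorphic changes of variables}

Let $T\in GL_n(\C)$, let $h>0$, and let $f$ be a holomorphic polynomial. The map $(z,w)\mapsto(z_0+Tz,f(z)+hw)$ pulls $\Sigma$ back to the graph of
\begin{equation}\label{eq:change}
\tilde u(z,t)=h^{-1}\big[u(z_0+Tz,\re f(z)+ht)-\im f(z)\big].
\end{equation}
At corresponding points,
\begin{equation}\label{eq:covariance}
\tilde u_t=u_t,\qquad
T^{\top}u_z=h\tilde u_z-\tfrac12(\tilde u_t+i)f_z,\qquad
\cL[\tilde u](\xi,\bar\xi)=h^{-1}\cL[u](T\xi,\overline{T\xi}).
\end{equation}
So $\tilde u$ solves an equation of the form \eqref{eq:main}, and it has the same Lipschitz constant in $t$ as $u$.

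\subsection{External estimates}

\begin{theorem}[Dirichlet problem in a ball]\label{thm:ball}
Let $B_1\subset\C^n$, let $\bar g>0$ be a constant, and let $\varphi\in C^\infty(\overline B_1)$ satisfy $\|\varphi\|_{C^2}\le M$, where $M\ge1$. There is a plurisubharmonic $v\in C^\infty(\overline B_1)$ with $\det v_{j\bar k}=\bar g$ and $v=\varphi$ on $\partial B_1$. Moreover,
\[
\|v\|_{C^1(B_1)}+\|D^2v\|_{L^\infty(B_{3/4})}\le CM,
\qquad
[D^2v]_{C^{1/2}(B_{1/4})}\le CM^{C_n},
\]
where $C=C(n,\bar g)$.
\end{theorem}

Existence is from \cite{CKNS}. The $C^1$ bound follows from the barriers $\varphi\pm CM(1-|z|^2)$ and the maximum principle. The interior Hessian bound is the estimate of Bedford and Taylor \cite{BT}, applied to $v/M$. The last bound follows from Calabi's interior third-order estimate \cite{RS} and the Schauder estimate for the Laplacian. The polynomial dependence of Calabi's estimate on the bound for $v_{j\bar k}$ is explicit in \cite{SW}.

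We also use two standard facts about linear equations. A continuous viscosity subsolution of a linear degenerate elliptic equation with smooth coefficients is a distributional subsolution \cite{Ishii}. Distributional solutions of an equation satisfying H\"ormander's bracket condition are smooth, with interior estimates \cite{Hor}.

\section{The distance along complex lines}\label{sec:distance}

Let $\Sigma_z=\{w:(z,w)\in\Sigma\}$. For a point $X=(z,w)$ above $\Sigma$, put
\[
d(X):=\dist(w,\Sigma_z),\qquad \Psi:=-\log d .
\]
We consider only points for which the distance is attained in the interior of the domain of $u$. The next lemma is a quantitative form of the plurisubharmonicity of the Hartogs radius.

\begin{lemma}\label{lem:Psi}
Let $u$ be continuous and $L$-Lipschitz in $t$. Suppose that $\cL[\varphi]\ge0$ and $\det\cL[\varphi]\ge\kappa^n$, with $\kappa\ge0$, whenever $\varphi$ touches $u$ from above. Then $\Psi$ is plurisubharmonic. If $d\le d_0$ on an open set, then on compact subsets of that set every sufficiently fine mollification $\tilde\Psi$ of $\Psi$ satisfies
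\begin{equation}\label{eq:Psi}
\big(\det\cS[\tilde\Psi]\big)^{1/n}\ge\frac{\kappa}{d_0\sqrt{1+L^2}} .
\end{equation}
\end{lemma}

\begin{proof}
Let $\psi\in C^2$ touch $\Psi$ from above at $X_0=(z_0,w_0)$, and let $Y_0=(z_0,w_0+\zeta_0)\in\Sigma$ be a nearest point. For $(z,w)\in\Sigma$ near $Y_0$ and $\zeta$ near $\zeta_0$ we have
\[
\psi(z,w-\zeta)+\log|\zeta|\ge0,
\]
with equality at $(Y_0,\zeta_0)$. Differentiating in $\zeta$ gives $\psi_w(X_0)=1/(2\zeta_0)$.

Fix $\mu\in\C^n$, let $\zeta(z)=\zeta_0+\mu\cdot(z-z_0)$, and set
\[
\varrho(z,w):=\psi(z,w-\zeta(z))+\log|\zeta(z)| .
\]
The differential of $\varrho$ at $Y_0$ equals that of $\psi$ at $X_0$, so it does not depend on $\mu$. Since $\Sigma_{z_0}$ is an $L$-Lipschitz graph,
\[
\partial_s\varrho(Y_0)=\frac{\im\zeta_0}{|\zeta_0|^2}\le-\frac1{d(X_0)\sqrt{1+L^2}} .
\]
As $\varrho\ge0$ on $\Sigma$, the set $\{\varrho=0\}$ is the graph of a function touching $u$ from above. Its slope $b$ is independent of $\mu$. The function $\log|\zeta(z)|$ is pluriharmonic. By \eqref{eq:level}, the form $\xi\mapsto\psi_{V\bar V}$ with $V=(\xi,(b-\mu)\cdot\xi)$ is therefore nonnegative, and the $n$th root of its determinant is at least $\kappa/(d(X_0)\sqrt{1+L^2})$.

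Since $\mu$ is arbitrary, $\Psi$ is plurisubharmonic. Moreover, for every $\lambda\in\C^n$ and every positive Hermitian matrix $A$ with $\det A=1$,
\[
\sum_{j,k}A^{j\bar k}\Psi_{V_j\bar V_k}\ge\frac{n\kappa}{d_0\sqrt{1+L^2}},
\qquad V_j=\partial_{z_j}+\lambda_j\partial_w,
\]
in the viscosity sense. These linear inequalities have constant coefficients, so they pass to $\tilde\Psi$. Minimizing pointwise over $\lambda$ and $A$ gives \eqref{eq:Psi}.
\end{proof}

\section{A two-scale maximum principle}\label{sec:twoscale}

Let $\eta(\xi)$ and $\chi(\zeta)$ be the probability densities on $\C^n$ and $\C$ that are proportional to $(1-|\xi|^2)_+^6$ and $(1-|\zeta|^2)_+^6$.

\begin{proposition}\label{prop:twoscale}
Let $u\in C^1(\Omega)$ solve \eqref{eq:main}, and let $1<\gamma_0<\gamma<2$. Let $p_j\to p_\infty\in\Omega$, and let $\delta_j,h_j,R_j\to0$ be positive numbers with
\begin{equation}\label{eq:scales}
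\delta_j+h_j=o(R_j),\qquad h_j^n=o\big(R_j^2\delta_j^{2n-2}\big).
\end{equation}
Suppose that for each fixed $r>0$ and all large $j$,
\begin{equation}\label{eq:growth}
\omega(p,r\delta_j)\le C_0h_j\max\{r^{\gamma_0},r^\gamma\}
\qquad\text{for all }p\in B_{R_j}(p_j).
\end{equation}
Then
\[
\limsup_{j\to\infty}\ \frac1{h_j}\int\phi_{p_j}(\delta_j\xi)\,\eta(\xi)\,d\xi\le0 .
\]
\end{proposition}

\begin{proof}
We drop the index $j$. The proof uses parameters
\[
\rho\ \text{small},\quad K\ \text{large},\quad \vartheta\ \text{small},\quad \sigma\ \text{small},\quad N\ \text{large},
\]
chosen in this order, after which $j\to\infty$. Unless stated otherwise, constants may depend on $\rho,K,\vartheta,\sigma$, but not on $N$, $j$ or $p$. We write $\eps$ for any quantity bounded in absolute value by $C'\sigma+C/N+o(1)$, where $C'$ is independent of $\sigma$.

\smallskip
\noindent\emph{Step 1: the averages.}
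Put $c=u_t(p_\infty)$ and $\ell(w)=\im w-c\re w$. Given $p\in B_R(p_j)$, introduce local coordinates $(z',w')$ by
\[
z=z_p+\delta z',\qquad w=w_p+\delta\,b_p\cdot z'+hw',
\]
and write $\phi(z')=\phi_p(\delta z')/h$. Define
\[
G_r(p):=\int\phi(r\xi)\eta(\xi)\,d\xi,\qquad
m_r(p):=\int\phi(r\xi)\Delta\eta(\xi)\,d\xi .
\]
In these coordinates the right-hand side of the equation, evaluated on any test function, is $(1+o(1))\kappa^n$, where
\[
\kappa:=\bar g^{1/n}\delta^2/h,\qquad \bar g:=g\big(p_\infty,u(p_\infty),Du(p_\infty)\big).
\]
Since $u_t=c+o(1)$, the slice of $\Sigma$ over $z'$ is locally within $o(1)$ of the line $\ell(w')=\phi(z')$. Hence
\begin{equation}\label{eq:model}
\Psi=\text{const}-\log\big(\ell(w')-\phi(z')\big)+o(1)
\qquad\text{for }|z'|\le2K,\ |w'-iN|\le2\sigma N .
\end{equation}
The constant is independent of $p$, and the error is uniform in $p$. We replace $\Psi$ by a mollification so fine that \eqref{eq:model} persists. By Lemma~\ref{lem:Psi}, in the same region and coordinates,
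\begin{equation}\label{eq:detPsi}
\big(\det N\cS[\Psi]\big)^{1/n}\ge(1-\eps)\kappa .
\end{equation}

For $r\in\{1,K\}$, $X=(z,w)$ and $b\in\C^n$, define
\[
F(X,b):=\iint\Psi\big(z+r\delta\xi,\ w+r\delta\,b\cdot\xi+\sigma Nh\zeta\big)\,\eta(\xi)\chi(\zeta)\,d\xi\,d\zeta .
\]
This function is smooth and plurisubharmonic in $(X,b)$. We study it near the point
\[
Y(p):=(z_p,w_p+iNh),
\]
that is, near $(z',w')=(0,iN)$, writing $b=b_p+(h/\delta)b'$. From now on all derivatives are taken in $(z',w',b')$.

Derivatives of $F$ of order at most two can be moved onto the kernels. So, up to a constant and an error that is $o(1)$ in $C^2$, \eqref{eq:model} gives
\begin{equation}\label{eq:Fmodel}
F=\int\Lambda\big(\ell(w')+r\ell(b'\cdot\xi)-\phi(z'+r\xi)\big)\eta(\xi)\,d\xi,
\qquad
\Lambda(y):=-\int\log\big(y+\sigma N\ell(\zeta)\big)\chi(\zeta)\,d\zeta .
\end{equation}
For $y=N+O(1)$ we have $\Lambda'=-(1+\eps)/N$ and $\Lambda''=(1+\eps)/N^2$. Consequently, for bounded $b'$:
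\begin{enumerate}[label=\textup{(\alph*)},leftmargin=2.2em]
\item the real Hessian of $F$ in $b'$, and its complex Hessian in $(w',b')$, are at least $c_1N^{-2}$, for a constant $c_1>0$;
\item the gradient of $F$ in $b'$ at $b'=0$ is $O(N^{-2})$, because $\int\xi\eta=0$;
\item the entries of the complex Hessian that pair $z'$ with $(w',b')$ are $O(N^{-2})$.
\end{enumerate}
For (c), move the $z'$-derivative onto the kernel, which then has integral zero, and use $\Lambda'(y)-\Lambda'(N)=O(N^{-2})$.

By (a) and (b), on a fixed large ball of values of $b'$ the function $F(X,\cdot)$ has a unique minimum. This minimum is interior and nondegenerate. Let $U_r(X)$ be the minimum value. It is a smooth function on a neighborhood of the translated graph $\{Y(p)\}$. By \eqref{eq:Fmodel},
\begin{equation}\label{eq:U}
U_r(Y(p))=\text{const}+|\Lambda'(N)|\big(G_r(p)+\eps\big),
\qquad
\partial_{s'}U_r(Y(p))=-\frac{1+\eps}N ,
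\end{equation}
where $s'=\im w'$ and the constant does not depend on $p$.

\smallskip
\noindent\emph{Step 2: the complex Hessian of $U_r$.}
The issue here is that a minimum of plurisubharmonic functions need not be plurisubharmonic; compare Kiselman's minimum principle \cite{Kis}. Let $b'(X)$ be the minimizer. For a $(1,0)$-vector $V$ at $Y(p)$, put $\beta=\partial_Vb'$ and $\tilde\beta=\partial_{\bar V}b'$. Let $P=(V,\beta)$ and $Q=(0,\tilde\beta)$, regarded as $(1,0)$-vectors in the variables $(X,b')$. Since $F$ is stationary in $b'$,
\begin{equation}\label{eq:second}
(U_r)_{V\bar V}=F_{P\bar P}+F_{Q\bar Q}+2\re F_{PQ}.
\end{equation}
Set $V_\xi=V+r(\beta\cdot\xi)\partial_{w'}$ and $E_k=\partial_{z'_k}+b'_k\partial_{w'}$. Then
\[
F_{P\bar P}=\iint\Psi_{V_\xi\bar V_\xi}\,\eta\chi,
\qquad
F_{PQ}=r\iint(\tilde\beta\cdot\xi)\,\partial_{w'}\partial_{V_\xi}\Psi\ \eta\chi .
\]
We have $\xi_k\eta=-\partial_{\bar\xi_k}\eta_1$, where $\eta_1=\frac17(1-|\xi|^2)\eta$. Also, $V_\xi$ is holomorphic in $\xi$. Integrating by parts in $\bar\xi_k$ and in $\zeta$ therefore gives
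\[
F_{PQ}=-\frac{r^2}{\sigma N}\sum_k\tilde\beta_k\iint\Psi_{V_\xi\bar E_k}\ \eta_1\,\partial_\zeta\chi .
\]
Only the complex Hessian of $\Psi$, which is nonnegative, appears here. For each fixed $\zeta$,
\begin{equation}\label{eq:mass}
\int\sum_k\Psi_{E_k\bar E_k}\,\eta\,d\xi=\frac1{4r^2}\int\Psi\,\Delta\eta\,d\xi
=\frac1N\Big(\frac{m_r(p)}{4r^2}+\eps\Big)
\end{equation}
by \eqref{eq:model}. Since $|\partial_\zeta\chi|^2/\chi$ is bounded, the Cauchy--Schwarz inequality yields
\[
|F_{PQ}|\le CN^{-3/2}|\tilde\beta|\,F_{P\bar P}^{1/2}.
\]
By (a), $F_{Q\bar Q}\ge c_1N^{-2}|\tilde\beta|^2$. So \eqref{eq:second} gives the multiplicative bound
\begin{equation}\label{eq:mult}
(U_r)_{V\bar V}\ge(1-C/N)\,F_{P\bar P}\ge0 .
\end{equation}

Let $\cS_r:=N\cS[U_r](Y(p))$. The vectors $V_\xi$ and $V$ have the same $z'$-component. Thus \eqref{eq:mult} gives $\cS_r\ge(1-C/N)\iint N\cS[\Psi]\,\eta\chi$. By \eqref{eq:detPsi} and the concavity of $\det^{1/n}$,
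\begin{equation}\label{eq:detS}
(\det\cS_r)^{1/n}\ge(1-\eps)\kappa .
\end{equation}

Next we compute the trace. The function $F(\cdot,b')$ touches $U_r$ from above, so $\tr\cS_r\le N\sum_kF_{E_k\bar E_k}$. Conversely, let $V$ have $z'$-component $\partial_{z'_k}$. Then (a) and (c) give $F_{P\bar P}\ge F_{E_k\bar E_k}-CN^{-2}$. Combining these bounds with \eqref{eq:mass} and \eqref{eq:mult}, we obtain
\begin{equation}\label{eq:traceS}
\tr\cS_r=\frac{m_r(p)}{4r^2}+\eps .
\end{equation}
In particular $\cS_r\le CI$, and then \eqref{eq:detS} gives
\begin{equation}\label{eq:least}
\cS_r\ge c_2\kappa^nI .
\end{equation}

\smallskip
\noindent\emph{Step 3: the contact point.}
Using the original Euclidean norm in the last term, let
\[
\Theta(X):=(1-\vartheta)U_1(X)+\vartheta U_K(X)-\frac{C_1}{NR^2}|X-Y(p_j)|^2 .
\]
By \eqref{eq:growth} and \eqref{eq:U}, for a sufficiently large constant $C_1$ the function $p\mapsto\Theta(Y(p))$ attains its maximum over $B_R(p_j)$ at an interior point $p$. At this point,
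\begin{equation}\label{eq:maxpoint}
(1-\vartheta)G_1(p_j)\le(1-\vartheta)G_1(p)+2\vartheta C_0K^\gamma+\eps .
\end{equation}

Work in the local coordinates at $p$. The $s'$-derivative of the penalty term is $O(h/(NR))=o(1)$. Its complex Hessian on unit complex tangent vectors of $\Sigma$ is $O(\delta^2/(NR^2))$. By \eqref{eq:scales}, this is $o(\kappa^n)$, and so it is negligible compared with \eqref{eq:least}. This is the only use of the second condition in \eqref{eq:scales}.

We have $\partial_{s'}\Theta=-(1+\eps)/N<0$. Hence the level set of $\Theta$ through $Y(p)$, translated down by $iNh$, is the graph of a function $\varphi$ touching $u$ from below at $p$. By \eqref{eq:level},
\[
\cL[\varphi]\ge(1-\eps)\big((1-\vartheta)\cS_1+\vartheta\cS_K\big).
\]
The supersolution property now gives
\[
\det\big((1-\vartheta)\cS_1+\vartheta\cS_K\big)\le(1+\eps)\kappa^n .
\]
Let $\mu_1,\dots,\mu_n$ be the eigenvalues of $\cS_K^{-1}\cS_1$. Together with \eqref{eq:detS}, the last inequality implies
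\[
\sum_i\Big[\log\big((1-\vartheta)\mu_i+\vartheta\big)-(1-\vartheta)\log\mu_i\Big]\le\eps .
\]
Every term is nonnegative, and a term with $\mu_i\ge2$ is at least a positive constant depending only on $\vartheta$. Thus $\cS_1\le2\cS_K$. By \eqref{eq:traceS} and \eqref{eq:growth},
\begin{equation}\label{eq:smallmass}
m_1(p)\le2K^{-2}m_K(p)+\eps\le C(n)C_0K^{\gamma-2}+\eps .
\end{equation}

\smallskip
\noindent\emph{Step 4: conclusion.}
Write $\eta-\rho^{-2n}\eta(\cdot/\rho)=\Delta k$, where $k$ is radial and vanishes outside the unit ball. Then $0\le k\le C(n,\rho)\eta$. By \eqref{eq:model}, $\phi$ is within $\eps$ of the subharmonic function $N\Psi(\cdot,iN)+\text{const}$. Hence
\[
G_1(p)\le G_\rho(p)+C(n,\rho)\,m_1(p)+\eps\le C_0\rho^{\gamma_0}+C(n,\rho)C_0K^{\gamma-2}+\eps .
\]
Insert this in \eqref{eq:maxpoint}. Choosing the parameters in the stated order makes $\limsup_jG_1(p_j)$ smaller than any given positive number.
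\end{proof}

\section{Almost quadratic separation from the complex tangent plane}\label{sec:horizontal}

We first compare the functions \eqref{eq:phi} at nearby points. Let
\[
q=\big(z_p+\xi_0,\ t_p+\re(b_p\cdot\xi_0)\big),
\]
and suppose that $|u_t-c|\le\eps_0$ in the region involved. With $\ell(w)=\im w-c\re w$, the definition gives
\begin{equation}\label{eq:shift}
\big|\phi_p(\xi_0+\xi)-\phi_p(\xi_0)-\phi_q(\xi)-\ell\big((b_q-b_p)\cdot\xi\big)\big|
\le\eps_0|b_q-b_p||\xi| .
\end{equation}
If $\eps_0\le\frac12$ and $|\xi_0|\le r$, taking the supremum over $|\xi|\le r$ gives
\begin{equation}\label{eq:slopes}
r|b_q-b_p|\le4\omega(p,2r)+2\omega(q,r).
\end{equation}

\begin{proposition}\label{prop:horizontal}
Under the assumptions of Theorem~\ref{thm:main}, for every $\gamma<2$ one has $\omega(p,r)\le C_\gamma r^\gamma$ for small $r$, locally uniformly in $p$.
\end{proposition}

\begin{proof}
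We argue by blow-up, as in \cite{Simon}. We may assume that $\gamma>\gamma_0:=1+\alpha$. Put
\[
\nu:=n\gamma_0-2(n-1)=n\alpha-n+2\in(0,2).
\]
Fix a small ball $B\Subset\Omega$. For $p\in B$ let $d_p=\dist(p,\partial B)$ and $r_p=d_p^{2/\nu}$. For $\lambda>0$ define
\[
A_\lambda:=\sup_{p\in B,\ 0<r\le r_p}\ \frac{\omega(p,r)}{(r/r_p)^\gamma+\lambda(r/r_p)^{\gamma_0}} .
\]
This is finite, because $\omega(p,r)\le Cr^{\gamma_0}$. It suffices to show that $A_\lambda$ stays bounded as $\lambda\downarrow0$.

Suppose instead that $A_{\lambda_j}\to\infty$. Choose $(p_j,\delta_j)$ attaining at least half of the supremum, with $p_j$ converging. Set
\[
h_j=\omega(p_j,\delta_j),\qquad \tau_j=\delta_j/r_{p_j},\qquad R_j=d_{p_j}\tau_j^{\nu/4}.
\]
Since $\frac12A_{\lambda_j}\tau_j^\gamma\le h_j\le C\tau_j^{\gamma_0}$, we have $\tau_j\to0$. Moreover,
\[
h_j^n\delta_j^{2-2n}\le C\delta_j^\nu=C\tau_j^\nu d_{p_j}^2=o(R_j^2),
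\]
and $\delta_j+h_j=o(R_j)$. So \eqref{eq:scales} holds. The weight $r_p$ is comparable to $r_{p_j}$ on $B_{2R_j}(p_j)$. The choice of $(p_j,\delta_j)$ therefore gives \eqref{eq:growth} on that ball.

Let $\phi_j(\xi)=\phi_{p_j}(\delta_j\xi)/h_j$. By \eqref{eq:growth}, \eqref{eq:shift} and \eqref{eq:slopes}, these functions are locally uniformly Lipschitz. A subsequence converges locally uniformly to a function $\phi$ on $\C^n$ with
\begin{equation}\label{eq:limit}
\sup_{|\xi|\le1}|\phi|=1,\qquad |\phi(\xi)|\le C_0\max\{|\xi|^{\gamma_0},|\xi|^\gamma\}.
\end{equation}
By \eqref{eq:model}, on any given ball $-\log(N-\phi)$ is subharmonic for all large $N$. Hence $\phi$ is subharmonic.

Fix $\xi_0$, and let $q_j$ be the point associated with $p_j$ and $\delta_j\xi_0$ as in \eqref{eq:shift}. Apply Proposition~\ref{prop:twoscale} at $q_j$. The linear term in \eqref{eq:shift} has mean zero, so
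\[
\int\phi(\xi_0+\xi)\eta(\xi)\,d\xi\le\phi(\xi_0).
\]
A subharmonic function with this property at every point is harmonic. Since $\gamma<2$, the bound in \eqref{eq:limit} makes $\phi$ affine. Since $\gamma_0>1$, it then gives $\phi=0$. This contradicts the normalization in \eqref{eq:limit}.
\end{proof}

\section{Solutions close to a quadric}\label{sec:flat}

Give $z$ weight one and $t$ weight two. Put $\|(z,t)\|=\max\{|z|,|t|^{1/2}\}$ and $Q_r=\{\|x\|<r\}$. Fix constants $L,\Lambda_0,c$ and a positive function $g_0\in C^\infty(\R)$ with $g_0(c)=1$. The model solution is
\[
P_0(z,t):=|z|^2+ct,\qquad \det\cL[P_0]=g_0(\partial_tP_0).
\]
Constants in this section may depend on these data.

A sequence $(u_j,g_j,P_j)$ is called \emph{admissible} if:
\begin{itemize}[leftmargin=2em]
\item $u_j$ is continuous, is $L$-Lipschitz in $t$, and solves \eqref{eq:main} with right-hand side $g_j\le\Lambda_0$;
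\item $g_j(x,u,Du)\to g_0(u_t)$ in $C^\infty_{\rm loc}$, as functions of all their arguments;
\item $P_j\to P_0$ in $C^\infty_{\rm loc}$.
\end{itemize}

\begin{theorem}[Small perturbations]\label{thm:flat}
Let $(u_j,g_j,P_0)$ be admissible on domains exhausting $\C^n\times\R$, and suppose that $u_j\to P_0$ locally uniformly. Then, for every integer $m\ge2$, $u_j\in C^{m/2+1/4}_{\rm loc}(Q_1)$ for all large $j$.
\end{theorem}

For a smooth function $P$, a point $p$ and $r>0$, put $b=b[P](p)$ and
\[
\Phi_{p,r}(z,t):=\big(z_p+rz,\ t_p+r\re(b\cdot z)+r^2t\big),\qquad
u^{p,r}:=\frac{u\circ\Phi_{p,r}-P(p)-r\im(b\cdot z)}{r^2}.
\]
This is a change of the form \eqref{eq:change}, and it preserves $\det\cL$. Write $Q_r(p)=\Phi_{p,r}(Q_1)$. For $P=P_0$ one checks that $P_0^{p,r}=P_0$. In general $P^{p,r}$ and its $z$-gradient vanish at the origin. It follows from this and \eqref{eq:covariance} that
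\begin{equation}\label{eq:closed}
\text{rescaling an admissible sequence by }\Phi_{p_j,r_j}\text{, adapted to }P_j\text{, gives an admissible sequence,}
\end{equation}
provided that $p_j$ stays in a compact set and $r_j$ is bounded above.

Let $\cF[P]=\log\det\cL[P]-\log g(x,P,DP)$, and let $\cD_P$ be its linearization at $P$. Let $\cD$ denote the linearization for the model $(P_0,g_0)$.

\subsection{The linear operator}

In the coordinates $z$ and $\tau=(1+c^2)t+c|z|^2$, the vector fields of $P_0$ are $Z_j=\partial_{z_j}+i\bar z_j\partial_\tau$. In these coordinates
\[
2\cD=\sum_j(Z_j\bar Z_j+\bar Z_jZ_j)+\beta_0\partial_\tau
\]
for a real constant $\beta_0$. This operator is homogeneous of degree two, is invariant under the maps $\Phi_{p,1}$, and satisfies H\"ormander's condition.

In the coordinates $(z,t)$, the difference $\cD-\frac14\Delta_z$ lowers the degree in $t$. By induction on that degree, $\cD$ maps the homogeneous polynomials of weighted degree $k$ onto those of weighted degree $k-2$.

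\begin{lemma}\label{lem:barrier}
There is a positive function $\Gamma$, smooth away from the origin and homogeneous of degree $-a$ for some $a\in(2n,2n+1)$, such that $\cD\Gamma>0$.
\end{lemma}

\begin{proof}
Let $\zeta=\tau+i|z|^2$. Then $\bar Z_j\zeta=0$ and $Z_j\zeta=2i\bar z_j$. For a function $F$ of $\zeta$,
\[
2\cD F=8|z|^2F_{\zeta\bar\zeta}+2ni(F_\zeta-F_{\bar\zeta})+\beta_0(F_\zeta+F_{\bar\zeta}).
\]
It follows that $\Gamma_0=|\zeta^{-n/2-i\beta_0/4}|^2$ satisfies $\cD\Gamma_0=0$; this is a kernel of Folland--Stein type \cite{FS}. It is positive and homogeneous of degree $-2n$, and $Z\Gamma_0\ne0$ where $z\ne0$.

Let $\Gamma_1=\Gamma_0^{1+1/(4n)}$. Then $\cD\Gamma_1\ge0$, with strict inequality where $z\neq0$. On $\{z=0\}$ we have $\cD(\Gamma_1|z|^2/|\zeta|)=n\Gamma_1/|\zeta|>0$. So $\Gamma=\Gamma_1(1+\eps_1|z|^2/|\zeta|)$ works for small $\eps_1>0$.
\end{proof}

\subsection{Oscillation at the microscopic scale}

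A perturbation of size $\eps$ becomes a perturbation of size one at the scale $\sqrt\eps$. We treat this scale first.

\begin{lemma}\label{lem:micro}
There is $c_1>0$ with the following property. Let $(u_j,g_j,P_j)$ be admissible in $Q_2$, and let $u_j=P_j+\eps_j\phi_j$ with $0\le\phi_j\le1$ and $\eps_j\downarrow0$. Then, for large $j$,
\[
\osc_{Q_{\sqrt{\eps_j}}(p)}\phi_j\le1-2c_1\qquad\text{for all }p\in Q_1 .
\]
\end{lemma}

\begin{proof}
Suppose not. By \eqref{eq:closed} and a diagonal argument, there is an admissible sequence on exhausting domains with
\[
P_j\le u_j\le P_j+1,\qquad \sup_{Q_1}(u_j-P_j)\to1,\qquad \inf_{Q_1}(u_j-P_j)\to0 .
\]

\smallskip
\noindent\emph{The upper limit.}
Let $\bar u$ be the upper half-relaxed limit of any subsequence. It is an upper semicontinuous subsolution of the model equation. We have $\bar u\le P_0+1$, with equality at some point $x_*$. We claim that $\bar u\equiv P_0+1$.

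Otherwise $\bar u\le P_0+1-\delta$ on some box $Q_r(q)$, with $\delta>0$. Let $\Gamma_q=\Gamma\circ\Phi_{q,1}^{-1}$ and $k=\Gamma_q(x_*)/2$. For small $\eps>0$, the function $P_0+1-\eps(\Gamma_q-k)$ is a strict classical supersolution on the bounded set $\{\Gamma_q>k\}\setminus Q_r(q)$. It lies above $\bar u$ on the boundary of this set, and hence also at $x_*$. This is a contradiction.

\smallskip
\noindent\emph{Convergence of almost every slice.}
Fix a ball in $\C^n$, and a point $w_1$ lying above all the slices $\Sigma_{j,z}$ over this ball. By Lemma~\ref{lem:Psi}, the functions $z\mapsto-\log\dist(w_1,\Sigma_{j,z})$ are subharmonic, and they are uniformly bounded. Along every subsequence, their upper half-relaxed limit is the corresponding function for the graph of $P_0+1$. They therefore converge to it in $L^1$.

Use a countable dense set of points $w_1$, together with the Lipschitz bound in $t$. After passing to a subsequence we obtain, for almost every $z$,
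\begin{equation}\label{eq:slices}
u_j(z,\cdot)\to P_0(z,\cdot)+1\quad\text{locally uniformly.}
\end{equation}

\smallskip
\noindent\emph{The lower limit.}
Let $(z_j,t_j)\to(z_*,t_*)$ be points at which $u_j-P_j\to0$. Let $w_0$ lie far below the line $s=P_0(z_*,t)$, on its normal at $t=t_*$. For $|z-z_*|\le1$ define
\[
\mu_j(z):=\log\dist(w_0,\Sigma_{j,z}).
\]
Let $\mu^0$ and $\mu^1$ be the same function for the graphs of $P_0$ and $P_0+1$. Up to a constant, $\mu^0=\log(|z|^2-\ell(w_0))$, where $\ell(w)=\im w-c\re w$. This function is uniformly convex on the ball if $w_0$ is far enough down. Moreover $\mu^1\ge\mu^0+2\delta$ for some $\delta>0$. We have
\[
\mu_j\ge\mu^0-o(1),\qquad \mu_j(z_j)\to\mu^0(z_*),\qquad \mu_j\to\mu^1\ \text{a.e.},
\]
the last by \eqref{eq:slices}.

Suppose that a plurisubharmonic function $\psi\in C^2$ touches $\mu_j$ from below. Then the zero set of $\psi(z)-\log|w-w_0|$ touches the graph of $u_j$ from below. By \eqref{eq:level} and $g_j\le\Lambda_0$, we get $\det\psi_{j\bar k}\le C$ at the contact point. For a convex quadratic polynomial one has $\det_\R D^2\psi\le4^n(\det\psi_{j\bar k})^2$. Hence $\mu_j$ is a viscosity supersolution of the real Monge--Amp\`ere equation $\det D^2\mu=C$.

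Now slide affine functions from below, with slopes in a fixed small ball about $D\mu^0(z_*)$. For large $j$ the contact points are interior and lie in $\{\mu_j\le\mu^0+\delta\}$. By the Aleksandrov--Bakelman--Pucci estimate, that is, inf-convolution and the area formula, their measure is bounded below independently of $j$. This contradicts $\mu_j\to\mu^1$ almost everywhere.
\end{proof}

\subsection{Oscillation at the unit scale}

\begin{lemma}\label{lem:macro}
There are $R>2$ and $c_2>0$ with the following property. Let $(u_j,g_j,P_j)$ be admissible in $Q_{2R}$, and let $u_j=P_j+\eps_j\phi_j$ with $0\le\phi_j\le1$ and $\eps_j\downarrow0$. If $\|\cF_j[P_j]\|_{L^\infty}=o(\eps_j)$, then $\osc_{Q_1}\phi_j\le1-c_2$ for large $j$.
\end{lemma}

\begin{proof}
Drop the index $j$ and put $\rho=\sqrt\eps$. By Lemma~\ref{lem:micro}, for each $p\in Q_1$ either $\phi\ge c_1$ on $Q_\rho(p)$, or $\phi\le1-c_1$ on $Q_\rho(p)$. Suppose that the first alternative holds on a set $E$ with $|E|\ge|Q_1|/2$. The other case is the same with the signs reversed. Define
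\[
H(x):=\int_E\Gamma\big(\Phi_{p,1}^{-1}x\big)\,dp,
\qquad
I_k(x):=\int_E\big\|\Phi_{p,1}^{-1}x\big\|^{-a-k}\,dp .
\]
For large $j$, the set $\{p\in Q_1:\|\Phi_{p,1}^{-1}x\|\le r\}$ has measure at most $Cr^{2n+2}$. So $H$ is continuous, and
\[
H\le C,\qquad H\ge c_3>0\ \text{in }Q_1,\qquad H\le CR^{-a}\ \text{on }\partial Q_R .
\]
These constants do not depend on $R$. Fix $R$ so that $CR^{-a}\le c_3/2$.

Let $x\in Q_R$ lie outside all the boxes $Q_\rho(p)$, $p\in E$. Then $H$ is smooth near $x$. Since $2n<a<2n+1$,
\begin{equation}\label{eq:Ik}
I_1\le C,\qquad C^{-1}\le I_2\le C\rho^{2n-a}=o(\eps^{-1}),\qquad I_{2+k}\le\rho^{-k}I_2 .
\end{equation}
For each $p$, rescale by $\Phi_{p,r}$ with $r=\|\Phi_{p,1}^{-1}x\|$. By \eqref{eq:closed}, the rescaled linearized operator converges to $\cD$, uniformly in $p$ and $x$. Lemma~\ref{lem:barrier} and homogeneity then give, with $Z$ the vector fields of $P$,
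\begin{gather*}
\cD_PH\ge C^{-1}I_2,\qquad |ZH|\le CI_1,\qquad |H|+|DH|+|D^2H(Z,\bar Z)|\le CI_2,\\
|D^2H(Z,\partial_t)|\le CI_3,\qquad |H_{tt}|\le CI_4 .
\end{gather*}

For any $v$, the vector fields of $P+v$ are
\[
Z_k-\frac{Z_kv}{P_t+v_t+i}\,\partial_t .
\]
Writing $|v|_2=|v|+|Dv|+|D^2v(Z,\bar Z)|$, we therefore have
\[
\cF[P+v]=\cF[P]+\cD_Pv+O\big(|v|_2^2+|Zv||D^2v(Z,\partial_t)|+|Zv|^2|v_{tt}|\big)
\]
whenever the error term is small. Take $v=\eps(\theta H+k)$, where $\theta=c_1/C$ and $k$ is any bounded constant. By \eqref{eq:Ik}, the error is $o(\eps I_2)$. The constant contributes $o(\eps)$, because $\partial_ug_j\to0$. So at $x$ we have $\cL[P+v]>0$ and $\cF[P+v]>0$. Such a function cannot touch $u$ from below at $x$.

The inequality $\phi\ge\theta(H-c_3/2)$ holds on $\partial Q_R$, and on the boxes $Q_\rho(p)$ with $p\in E$. By the previous paragraph it holds throughout $Q_R$. Hence $\phi\ge\theta c_3/2$ in $Q_1$.
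\end{proof}

\begin{lemma}[Compactness]\label{lem:compact}
Let $(u_j,g_j,P_j)$ be admissible in $Q_1$, with $|u_j-P_j|\le\eps_j\to0$ and $\|\cF_j[P_j]\|_{L^\infty}=o(\eps_j)$. Then a subsequence of $(u_j-P_j)/\eps_j$ converges locally uniformly to a smooth solution of $\cD\phi=0$.
\end{lemma}

\begin{proof}
By \eqref{eq:closed}, Lemma~\ref{lem:macro} applies about every point and at every fixed small scale. Adding a constant of size $O(\eps_j)$ to $P_j$ does not affect its hypotheses. Iterating any fixed number of times shows that the functions $(u_j-P_j)/\eps_j$ are asymptotically equicontinuous on compact sets. Testing with $P_j+\eps_j\varphi$ shows that any limit is a viscosity solution of $\cD\phi=0$. It is smooth by \cite{Ishii,Hor}.
\end{proof}

\subsection{Improvement of flatness}

\begin{proof}[Proof of Theorem~\ref{thm:flat}]
Fix $m\ge2$. Let $\mathcal P$ be the space of polynomials of weighted degree at most $m$, normed by the sum of the absolute values of the coefficients. If $\cD\phi=0$, then the weighted Taylor polynomials of $\phi$ are also annihilated by $\cD$.

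Lemma~\ref{lem:compact} and a contradiction argument therefore give the following. For every small $\theta>0$ there are $\kappa>0$ and a $C^\infty_{\rm loc}$ neighborhood $\mathcal U$ of $g_0$ such that, if $P\in\mathcal P$, $g\in\mathcal U$, and
\begin{equation}\label{eq:state}
\|P-P_0\|\le\kappa,\qquad |u-P|\le\eps\le\kappa^2\ \text{in }Q_1,\qquad \|\cF[P]\|_{C^m(Q_1)}\le\kappa\eps,
\end{equation}
then some $H\in\mathcal P$ satisfies
\[
\cD H=0,\qquad \|H\|\le C,\qquad |u-P-\eps H|\le C\eps\theta^{m+1}\ \text{in }Q_{2\theta}.
\]
Here $C$ does not depend on $\theta$. We may take $\kappa$ as small as we like. By shrinking $\mathcal U$, we may also assume that the coefficients of $\cD_P-\cD$ are $O(\kappa)$ in $C^m$.

Assume in addition that $P$ and $P_z$ vanish at the origin. We have $\|\cF[P+\eps H]\|_{C^m}\le C\kappa\eps$. Apply the change $\Phi_{0,1}$ adapted to $P+\eps H$. Its slope is $O(\eps)$. It turns $P+\eps H$ into a polynomial $P'\in\mathcal P$ such that $P'$ and $P'_z$ vanish at the origin and $\|P'-P\|\le C\eps$.

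Let $\Pi$ be the Taylor polynomial of $\cF[P']$ of weighted degree $m-2$. Choose $H'\in\mathcal P$, containing only terms of weighted degree at least two, with $\cD H'=-\Pi$ and $\|H'\|\le C\kappa\eps$. Then
\[
\cF[P'+H']=\cF[P']-\Pi+O(\kappa^2\eps)\quad\text{in }C^m .
\]
Now dilate by $\theta$. The new solution $\tilde u$ and the new polynomial $\tilde P$, obtained from $P'+H'$, satisfy on $Q_1$
\[
|\tilde u-\tilde P|\le C\eps(\theta^{m-1}+\kappa),\qquad
\|\cF[\tilde P]\|_{C^m}\le C\kappa\eps(\theta^{m-1}+\kappa),\qquad
\|\tilde P-P_0\|\le\|P-P_0\|+C\eps .
\]
Choose $\theta$ and then $\kappa$ so small that $C(\theta^{m-1}+\kappa)\le\theta^{m-3/2}$. The last two conditions of \eqref{eq:state} are then reproduced, with $\eps$ replaced by $\theta^{m-3/2}\eps$.

Start from $u_j^{p,1}$ with $p\in Q_1$, the polynomial $P_0$, and $\eps_0=\kappa^2$. For large $j$, \eqref{eq:state} holds for all such $p$. The errors $\eps_k=\eps_0\theta^{k(m-3/2)}$ have sum $O(\kappa^2)$, so the polynomials remain within $\kappa$ of $P_0$. The composite changes of variables have bounded slopes and scales at most one. So for large $j$ all the right-hand sides lie in $\mathcal U$, and the iteration continues indefinitely.

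After $k$ steps, $u_j$ is within $C\theta^{k(m+1/2)}$ of a polynomial of degree at most $m$, on a box that contains the Euclidean ball of radius $C^{-1}\theta^{2k}$ about $p$. Hence the finite differences of $u_j$ of order $m+1$ and step $y$ are $O(|y|^{m/2+1/4})$ in $Q_1$. This characterizes $C^{m/2+1/4}_{\rm loc}$.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

In this section $c=u_t(p)$ and $\ell(w)=\im w-c\re w$. We also set $\bar g=g(p,u(p),Du(p))$ and
\[
g_0(\tau):=\bar g^{-1}g\big(p,u(p),\mathbf q(\tau)\big),
\]
where $\mathbf q(\tau)$ is the gradient with $u_t=\tau$ and $u_z=-\frac12(\tau+i)b_p$.

Every real quadratic polynomial in $z$ can be written as $\ell(f(z))+\mathcal H(z,\bar z)$, with $f$ holomorphic and $\mathcal H$ Hermitian.

\begin{proof}[Proof of Theorem~\ref{thm:point}]
Let $\varphi$ be the quadratic polynomial at $p$. Test with $\varphi\pm\eps|x-p|^2$. This shows that $\mathcal H:=\cL[\varphi](p)$ is positive definite and that $\det\mathcal H=\bar g$.

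The expansion at $p$ gives a holomorphic quadratic form $f$ such that
\[
\phi_p(\xi)=\ell(f(\xi))+\mathcal H(\xi,\bar\xi)+o(|\xi|^2).
\]
Choose $T$ with $\mathcal H(Tz,\overline{Tz})=|z|^2$. Apply the change
\[
(z,w)\longmapsto\big(z_p+rTz,\ w_p+r\,b_p\cdot Tz+r^2f(Tz)+r^2w\big).
\]
As $r\to0$, the transformed solutions converge locally uniformly to $P_0$. By \eqref{eq:covariance}, they form an admissible sequence with the function $g_0$ above. By Theorem~\ref{thm:flat}, for each $m$ the solution $u$ is of class $C^{m/2+1/4}$ in some neighborhood of $p$.

With $m=4$ we find that $u$ is $C^2$ near $p$. The same argument then applies at every nearby point and for every $m$. So $u$ is smooth near $p$.
\end{proof}

Corollary~\ref{cor:partial} follows, since a semiconvex function is locally Lipschitz and is twice differentiable almost everywhere.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
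Fix $p$. Let $\eps>0$ be small in terms of $n$ and $\alpha$, and put $\gamma=2-\eps$. For small $r$ define
\[
u_r(z,t):=r^{-2}\big[u(z_p+rz,\ t_p+r\re(b_p\cdot z)+r^2t)-u(p)-r\im(b_p\cdot z)\big]
\]
for $|z|\le2$ and $|t|\le1/r$. In this region $|\partial_tu_r-c|\le Cr^\alpha$. The right-hand side of the equation for $u_r$, evaluated on any test function, is $\bar g+O(r^\alpha)$.

\smallskip
\noindent\emph{Step 1: approximation by a solution independent of $t$.}
Let $\phi=u_r(\cdot,0)$. By Proposition~\ref{prop:horizontal}, \eqref{eq:shift} and \eqref{eq:slopes}, we have $|\phi|\le Cr^{-\eps}$. Moreover, near each point, $\phi(z+\xi)$ differs from an affine function of $\xi$ with slope $O(r^{-\eps})$ by at most
\[
Cr^{-\eps}\big(|\xi|^\gamma+r^\alpha|\xi|\big).
\]
The mollification $\phi^*$ of $\phi$ at scale $r^\alpha$ therefore satisfies
\[
|\phi^*-\phi|\le Cr^\alpha,\qquad \|\phi^*\|_{C^2(B_1)}\le M:=Cr^{-2\eps}.
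\]
Let $v$ be given by Theorem~\ref{thm:ball}, with boundary values $\phi^*$. On $B_1\times\{|t|<r^{-\alpha/4}\}$ consider
\[
v^\pm:=v(z)+ct\pm\big(r^{\alpha/3}t^2+r^{\alpha/4}(2-|z|^2)\big).
\]
For small $r$ we have $v^-\le u_r\le v^+$ on the boundary. Indeed, on the lateral part $|u_r-ct-v|\le Cr^{3\alpha/4}$. On the two ends $|u_r-ct-v|\le CM\ll r^{-\alpha/6}$.

Since $|b[v^\pm]|\le CM$ and $r^{\alpha/3}M^2\ll r^{\alpha/4}$,
\[
\cL[v^-]\ge v_{j\bar k}+\tfrac12r^{\alpha/4}I,\qquad
\cL[v^+]\le v_{j\bar k}-\tfrac12r^{\alpha/4}I .
\]
Now $\det^{1/n}$ is superadditive on nonnegative matrices, and $r^\alpha\ll r^{\alpha/4}$. So no vertical translate of $v^-$ can touch $u_r$ from below at an interior point, and no vertical translate of $v^+$ can touch it from above. Therefore
\begin{equation}\label{eq:approx}
|u_r-v-ct|\le2r^{\alpha/4}+r^{\alpha/3}t^2 .
\end{equation}

\smallskip
\noindent\emph{Step 2: normalization.}
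Write the second-order Taylor polynomial of $v$ at $0$ as $\ell(f(z))+\mathcal H(z,\bar z)$. By Theorem~\ref{thm:ball}, the coefficients of $f$ and $\mathcal H$ are $O(M)$, and the Taylor remainder is at most $CM^{C_n}|z|^{5/2}$. Since $\det\mathcal H=\bar g$, the eigenvalues of $\mathcal H$ are at least $C^{-1}M^{1-n}$.

Choose $T$ with $\mathcal H(Tz,\overline{Tz})=|z|^2$, and let $\varrho=r^{\alpha/16}$. Apply to $u_r$ the change
\[
(z,w)\longmapsto\big(\varrho Tz,\ f(\varrho Tz)+\varrho^2w\big).
\]
By \eqref{eq:approx}, on each compact set the resulting function differs from $P_0$ by at most
\[
CM^{C_n'}\big(\varrho^{1/2}+\varrho^{-2}r^{\alpha/4}\big).
\]
This tends to zero as $r\to0$, provided that $\eps$ was chosen small enough.

The composite change of variables has linear part $r\varrho T$ in $z$ and factor $r^2\varrho^2$ in $w$. Its holomorphic slope is $b_p+O(rM)$. By \eqref{eq:covariance}, the transformed right-hand sides are bounded and converge to $g_0(u_t)$ in $C^\infty_{\rm loc}$. So we again have an admissible sequence. By Theorem~\ref{thm:flat}, $u$ is $C^2$ near $p$, and Theorem~\ref{thm:point} completes the proof.
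\end{proof}

\section{Sharpness}\label{sec:sharp}

The necessity of the exponent is the content of \cite{GLM}. For completeness we give an example with constant curvature whose regularity is exactly the critical one. It is modeled on Pogorelov's example and on its complex version \cite{Blocki}.

\begin{proposition}\label{prop:sharp}
For every $n\ge2$ there is a viscosity solution of $\mathcal K[u]=1$ near the origin that is not $C^2$. It belongs to $C^{1,1-2/n}$ if $n\ge3$, and it is Lipschitz if $n=2$.
\end{proposition}

\begin{proof}
Write $z=(z_1,z')$, $x_1=\re z_1$ and $\sigma=|z'|^{2/n}$. We look for a solution of the form
\[
u=\sigma^{n-1}F(x_1,\sigma).
\]
Put $\mathsf D=(n-1+\sigma\partial_\sigma)/n$. For $z'\ne0$, a direct computation gives
\begin{gather*}
\det\cL[u]=\tfrac14(\mathsf DF)^{n-2}\big(F_{x_1x_1}\mathsf D^2F-(\mathsf DF_{x_1})^2\big),\\
|Du|^2=\sigma^{2n-2}F_{x_1}^2+4\sigma^{n-2}(\mathsf DF)^2 .
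\end{gather*}
By \eqref{eq:curvature}, the equation $\mathcal K[u]=1$ can be solved for $F_{x_1x_1}$. Its right-hand side is then analytic near the data $F(0,\sigma)=1$, $F_{x_1}(0,\sigma)=0$. The Cauchy--Kovalevskaya theorem gives an analytic solution $F$ near the origin.

The functions $\mathsf DF$ and $\mathsf D^2F$ are positive there. So $\cL[u]>0$ for $z'\ne0$, and $u$ has the stated regularity.

It remains to check the viscosity inequalities on $\{z'=0\}$. There is no upper test function, because $u\ge\frac12|z'|^{2-2/n}$. A lower test function $\varphi$ has a local maximum on $\{z'=0\}$ at the contact point. Hence $b_1[\varphi]=0$ and $\cL[\varphi]_{1\bar1}\le0$ at that point. If $\cL[\varphi]\ge0$, then $\det\cL[\varphi]=0$, and the supersolution inequality holds.
\end{proof}

\section{Further directions}\label{sec:further}

\subsection{Lipschitz solutions}
By Theorem~\ref{thm:point}, Corollary~\ref{cor:partial} would extend to all Lipschitz solutions if they were twice differentiable almost everywhere. We have not proved this. Pseudoconvexity controls averages of $u$ along complex directions. It does not by itself exclude thin valleys along complex curves, such as the curves in $\{z'=0\}$ in Proposition~\ref{prop:sharp}. The Hausdorff dimension of the singular set is also left open.

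\subsection{Other Levi curvatures}
Montanari and Lanconelli \cite{ML} consider the elementary symmetric functions $\sigma_k$ of the Levi eigenvalues. For $2\le k<n$ one expects the threshold $1-2/k$. Our argument does not cover this case. The function $\Psi$ is then not plurisubharmonic, and positivity of its complex Hessian is what gives the multiplicative bound \eqref{eq:mult}.

\end{document}
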